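\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\eg}{\operatorname{eg}}
\newcommand{\uc}{\operatorname{uc}}

\begin{document}
\title{The approximability of the orientable genus of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that approximating the orientable genus of a graph is equivalent, up to a constant factor in the ratio and a polynomial change in the input size, to approximating Min UnCut.

In one direction, we reduce Min UnCut to the genus of cubic graphs. By the recent hardness theorem for Min UnCut, the genus therefore has no constant-factor approximation unless $\mathrm{P}=\mathrm{NP}$. In the other direction, we obtain an $O(\sqrt{\log n})$-approximation for the genus of every $n$-vertex graph. Polylogarithmic ratios were not previously available even for bounded degree.

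The algorithm rests on a structural result. If a graph is embedded with minimum Euler genus $k$, then its orientable genus is $\Theta(k+\tau)$, where $\tau$ is the least number of vertices meeting all one-sided cycles.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}

The genus $g(G)$ of a graph $G$ is the smallest genus of an orientable surface in which $G$ embeds. Computing it is NP-hard~\cite{tho89}, even for cubic graphs~\cite{tho97}, although embeddability in a fixed surface can be tested in linear time~\cite{moh99}. Our subject is how well it can be approximated in polynomial time.

For graphs with many edges or few short cycles, Euler's formula is an effective tool. It gives a constant ratio when the average degree is at least $6+\epsilon$ (see~\cite{ckk}), and it underlies the approximation scheme of Jing and Mohar~\cite{jm} for dense graphs. Dowden, Kang and Krivelevich~\cite{dkk} used it to find the genus of sparse supercritical random graphs asymptotically. Their argument is that a short face needs a short cycle, while long faces use up too many edges to be numerous.

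Much less is known for arbitrary sparse graphs. For bounded degree, Chen, Kanchi and Kanevsky~\cite{ckk} obtained the ratio $O(\sqrt n)$, and Chekuri and Sidiropoulos~\cite{cs} found embeddings of genus $(g(G)\log n)^{O(1)}$. Kawarabayashi and Sidiropoulos studied the Euler genus, for which non-orientable surfaces are also allowed. They achieved the ratio $n^{1-\Omega(1)}$ in general~\cite{ks15} and a polylogarithmic ratio for bounded degree~\cite{ks19}. Such results do not pass automatically to $g(G)$, since graphs in the projective plane can have arbitrarily large genus~\cite{aby}.

On the negative side, additive approximation is hard~\cite{ckk}, but this says nothing about constant ratios. Jing and Mohar~\cite{jm} single out the existence of a constant-factor approximation for graphs of average degree at most $6$ as the major open problem in the area. They also record Mohar's conjecture that the problem is APX-hard for cubic graphs, which would exclude ratios close to $1$.

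We answer this problem by tying the genus to \emph{Min UnCut}. Here one must $2$-colour the vertices of a graph $H$ with as few monochromatic edges as possible, and we write $\uc(H)$ for the minimum. Min UnCut has a randomised $O(\sqrt{\log n})$-approximation~\cite{acmm}. It has no constant-factor approximation under the Unique Games Conjecture~\cite{kkmo}, and a recent preprint~\cite{oai} proves NP-hardness without this assumption.

\subsection{Main results}

Throughout, $\alpha\ge1$ denotes a non-decreasing function, and approximation algorithms run in polynomial time. We first show that the genus is at least as hard as Min UnCut:

\begin{Theorem}\label{hard}
If the genus of $n$-vertex cubic graphs can be approximated within a factor $\alpha(n)$, then Min UnCut on graphs with $m$ edges can be approximated within a factor $28\,\alpha(O(m^5))$.
\end{Theorem}

Combining this with~\cite{oai} (see Theorem~\ref{uncut}), we obtain:

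\begin{Corollary}\label{noconstant}
For every constant $C$, it is NP-hard to approximate the genus within a factor $C$, even for cubic graphs.
\end{Corollary}

This corollary is the only place where~\cite{oai} is used. Under the Unique Games Conjecture, it follows equally from~\cite{kkmo}.

The difficulty in our examples comes from orientability. Our second result measures the cost of orientability in every graph. For an embedding $\Pi$, let $\tau(\Pi)$ be the least number of vertices that meet all one-sided cycles.

\begin{Theorem}\label{structure}
There is an absolute constant $C$ such that, for every cellular embedding $\Pi$ of a connected graph $G$ in a surface of Euler genus $k$,
\[
g(G)\le 5\tau(\Pi)+6k \qquad\text{and}\qquad \tau(\Pi)\le C\,(g(G)+k).
\]
In particular, if $k$ is the minimum possible, then $g(G)=\Theta(k+\tau(\Pi))$.
\end{Theorem}

Exact formulae of this kind are known for the projective plane~\cite{fhrr} and the Klein bottle~\cite{rt}; see~\cite{ms} for related work on other surfaces. What matters for us is that $C$ does not depend on the surface. This leads to a converse of Theorem~\ref{hard}, with no restriction on the degrees:

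\begin{Theorem}\label{alg}
Suppose that Min UnCut on graphs with at most $m$ edges can be approximated within a factor $\alpha(m)$. Then, given any graph $G$ with $m$ edges, one can find an orientable embedding of genus $O(\alpha(8m))\,g(G)$ in polynomial time. In particular, the genus has a randomised $O(\sqrt{\log n})$-approximation.
\end{Theorem}

Table~\ref{table} collects the resulting bounds.

\begin{table}[ht]
\centering
\caption{Polynomial-time approximation ratios for the genus.}\label{table}
{\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l||l||l|}
\hline
$\Omega(n^2)$ edges & $1+\epsilon$ & See \cite{jm}\\ \hline
average degree at least $6+\epsilon$ & $O(1)$ & See \cite{ckk}\\ \hline
cubic graphs & no constant, unless $\mathrm P=\mathrm{NP}$ & Corollary~\ref{noconstant}\\ \hline
all graphs & $O(\sqrt{\log n})$ & Theorem~\ref{alg}\\ \hline
\end{tabular}}
\end{table}

\subsection{Techniques and outline of the paper}

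For Theorem~\ref{hard}, we apply the face count of~\cite{dkk} to a graph whose short cycles we have chosen ourselves. Euler's formula charges an embedding for each short cycle that it fails to use as a face. We arrange these cycles so that orientability forces failures in proportion to $\uc(H)$. A related reduction, from a cut problem to shortest homologous cycles on a given surface, appears in~\cite{cen}.

The other two theorems rely on a rigidity lemma (Lemma~\ref{rigid}). It says that a polyhedral embedding agrees with any other embedding, except near a number of vertices and faces that is linear in the two genera. We prove it by bounding the genus below by the rank of a matrix of intersection numbers, a device that goes back at least to~\cite{moh89}.

The algorithm first embeds the graph in a possibly non-orientable surface, and then orients this surface using Min UnCut. In the first stage we break the graph into connected pieces and contract them, as in the second part of~\cite{dkk}. We also borrow irrelevant edges from~\cite{rs}, an exponential growth argument in the spirit of~\cite{st,hk}, protrusion decompositions from~\cite{meta}, and the analysis of local search by separators from~\cite{ch,mr}.

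Section~\ref{prelim} contains definitions and quoted results. We prove Theorem~\ref{hard} in Section~\ref{hardsec}, Theorem~\ref{structure} in Section~\ref{structsec}, and Theorem~\ref{alg} in Section~\ref{algsec}. Section~\ref{discussion} lists some remaining questions.

\section{Preliminaries}\label{prelim}

\subsection{Notation and definitions}

Graphs are finite and simple, apart from the radial graphs defined below. We write $|G|$ and $e(G)$ for the numbers of vertices and edges. We follow~\cite{mt} for embeddings, which are represented by rotation systems with edge signatures. An embedding is \emph{cellular} if all faces are open discs. Any embedding of a connected graph can be made cellular without increasing the Euler genus or losing orientability.

\begin{Definition}
The \emph{Euler genus} of a closed connected surface is $2-\chi$, where $\chi$ is its Euler characteristic. For an arbitrary compact surface, we cap the boundary circles with discs and sum over the components. We write $\eg(G)$ for the least Euler genus of a surface containing $G$, so that $\eg(G)\le 2g(G)$.
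\end{Definition}

\begin{Definition}
The \emph{radial graph} of a cellular embedding has one \emph{node} for each vertex and one for each face. For each corner of a face, it has an edge from that face to the vertex at the corner. It is drawn in the same surface, which it divides into \emph{quadrangles}, one for each edge of the original graph. Distance in this graph is called \emph{radial distance}.
\end{Definition}

\subsection{Key facts}

The next two statements are standard (see~\cite{mt}).

\begin{Theorem}[Euler's formula]\label{euler}
A cellular embedding of a connected graph $G$ with $f$ faces has Euler genus $e(G)-|G|-f+2$. Consequently, if $\eg(G)\le k$, then:
\begin{itemize}
\item[(i)] $e(G)\le 3(|G|+k)$, and $e(G)\le 2(|G|+k)$ if $G$ is bipartite;
\item[(ii)] $e(G)\le 6(|X|+k)$ if $G$ is bipartite with classes $X,Y$ and all degrees in $Y$ are at least $3$.
\end{itemize}
\end{Theorem}

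\begin{Lemma}\label{surf}
\begin{itemize}
\item[(i)] The Euler genus of a compact surface is the rank of its intersection form modulo $2$. In particular, it is at least the sum of the Euler genera of any disjoint subsurfaces.
\item[(ii)] Gluing two boundary arcs together raises the Euler genus by at most $2$. Two vertices of an embedded graph can be identified by adding a tube, which raises the Euler genus by at most $2$ and can be done preserving orientability.
\item[(iii)] If a regular neighbourhood of a connected graph in a closed connected surface has the same Euler genus as the surface, then the graph is cellularly embedded.
\item[(iv)] Suppose that a $3$-connected graph is cellularly embedded in a surface other than the sphere, and that every non-contractible closed curve meets it at least three times. Then all faces are bounded by cycles, and any two of these cycles are disjoint or meet in one vertex or in one edge.
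\end{itemize}
\end{Lemma}

The genus is additive over components~\cite{mt}. For the Euler genus, we need a little more:

\begin{Theorem}[\cite{mil,ric}; see also \cite{mt}]\label{additive}
If $G_1\cap G_2$ is empty, a single vertex, or a single edge with its ends, then $\eg(G_1\cup G_2)=\eg(G_1)+\eg(G_2)$.
\end{Theorem}

We next recall two results on separators.

\begin{Theorem}[\cite{dv,lt}]\label{sep}
Let $G$ have $n$ vertices and genus at most $g$, and let $s\ge1$. Then one can delete $O(\sqrt{gn}+n/\sqrt s)$ vertices so that every remaining component has at most $s$ vertices.
\end{Theorem}

\begin{Theorem}[\cite{rs,rst}]\label{wall}
\begin{itemize}
\item[(i)] A planar graph of large treewidth $w$ contains a subdivided wall of height $\Omega(w)$. A subdivided wall of fixed height can be found in polynomial time if one exists.
\item[(ii)] Let $P$ have treewidth $w$ and let $T\subseteq V(P)$. Then $P$ is the union of edge-disjoint subgraphs $P_1,P_2$ such that $S=V(P_1)\cap V(P_2)$ has at most $w+1$ vertices, and each $P_i-S$ contains at most $2|T|/3$ vertices of $T$.
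\end{itemize}
\end{Theorem}

Finally, we state the two results on Min UnCut.

\begin{Theorem}\label{uncut}
\begin{itemize}
\item[(i)] Min UnCut on $n$-vertex graphs has a randomised polynomial-time $O(\sqrt{\log n})$-approximation~\cite{acmm}.
\item[(ii)] For every fixed $C>1$, approximating Min UnCut within a factor $C$ is NP-hard, even on simple unweighted graphs~\cite{oai}.
\end{itemize}
\end{Theorem}

\section{Cubic graphs: proof of Theorem~\ref{hard}}\label{hardsec}

In this section we turn an instance $H$ of Min UnCut into a cubic graph $G$. Each vertex of $H$ becomes a hexagonal torus, and each edge joins two tori along a slit, reversing orientation. We list the short cycles of $G$ in Lemma~\ref{short}, and count faces in Lemma~\ref{count}.

We may treat the components of $H$ separately and solve the bipartite ones exactly. So let $H$ be connected and non-bipartite, with edges $e_1,\dots,e_m$. Put
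\[
w=2m+1,\qquad L=2m(w+4),\qquad x_j=2j(w+4).
\]

Let $T$ be the cubic graph on $\mathbb Z_L^2$ with all horizontal edges $(x,y)(x+1,y)$, and with the vertical edges $(x,y)(x,y+1)$ for which $x+y$ is even. For $x+y$ even, the \emph{brick} $Q(x,y)$ is the $6$-cycle on $\{x,x+1,x+2\}\times\{y,y+1\}$. The $L^2/2$ bricks are the faces of the usual embedding of $T$ in the torus, and they are the only cycles of length at most $6$.

Take a copy $T_v$ of $T$ for each $v\in V(H)$, with vertices $(x,y)_v$. For each edge $e_j=uv$ and each $x\in\{x_j,x_j+2,\dots,x_j+2w\}$, delete the vertical edge $(x,0)(x,1)$ from both $T_u$ and $T_v$, and add the two \emph{links}
\[
(x,0)_u(x,0)_v\qquad\text{and}\qquad (x,1)_u(x,1)_v .
\]
The result is a connected cubic graph $G$ with $O(m^5)$ vertices.

The edge $e_j$ destroys $2(w+2)$ bricks. It creates $2w$ \emph{cross hexagons}, each consisting of two consecutive links at the same height and two horizontal paths of length $2$. By a \emph{hexagon} we mean a surviving brick or a cross hexagon. There are $|G|/2-4m$ hexagons.

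\begin{Lemma}\label{short}
Every cycle of length at most $6$ in $G$ is a hexagon.
\end{Lemma}
\begin{proof}
This is clear for cycles without links. The $x$-coordinates of links from different edges of $H$ are at least $8$ apart, so we may assume that all links of the cycle come from one edge $uv$.

The reflection $(x,y)\mapsto(x,1-y)$ is an automorphism of $T$. Consider the map
\begin{equation}\label{fold}
(x,y)_u\mapsto(x,y),\qquad (x,y)_v\mapsto(x,1-y).
\end{equation}
It sends each link of $uv$ to the vertical edge that it replaced, and it sends adjacent edges of the cycle to distinct edges. The image of the cycle is therefore a closed non-backtracking walk of length at most $6$, and hence a brick. The cycle has a positive even number of links, so both vertical edges of this brick come from links. Thus the cycle is a cross hexagon.
\end{proof}

Call a hexagon \emph{lost} in an embedding if it does not bound a face.

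\begin{Lemma}\label{count}
If a cellular orientable embedding of $G$ has genus $\gamma$ and loses $z$ hexagons, then
\[
\frac z{14}\le\gamma\le w+\frac z2 .
\]
\end{Lemma}
\begin{proof}
Since $G$ is cubic, facial walks do not backtrack and no cycle bounds two faces. By Lemma~\ref{short}, exactly $f'=|G|/2-4m-z$ faces have length $6$, and all others have length at least $7$. The lengths sum to $3|G|$, so the number $f$ of faces satisfies
\[
f'\le f\le f'+\frac{3|G|-6f'}{7}=\frac{|G|}2-\frac{4m+z}{7}.
\]
Both bounds now follow from Euler's formula $2\gamma=2+|G|/2-f$.
\end{proof}

It remains to relate lost hexagons to colourings of $H$.

\begin{proof}[Proof of Theorem~\ref{hard}]
An orientable embedding of $G$ is given by a rotation at each vertex. Give a vertex the sign $+$ if its rotation is the clockwise one in $T$, with a link standing in for the edge it replaced, and the sign $-$ otherwise.

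A cycle in a cubic graph bounds a face exactly when all other edges leave it on the same side. Hence a brick bounds a face if and only if its six signs are equal. The reflection in~\eqref{fold} reverses orientation. So a cross hexagon bounds a face if and only if it has one sign on its three vertices in $T_u$, and the opposite sign on its three vertices in $T_v$.

Take an optimal colouring of $H$ by $+$ and $-$, and give every vertex of $T_v$ the colour of $v$. This loses exactly $2w\uc(H)$ hexagons. By Lemma~\ref{count}, and since $\uc(H)\ge1$,
\begin{equation}\label{upper}
g(G)\le w+w\uc(H)\le 2w\uc(H).
\end{equation}

Conversely, take an embedding of genus $\gamma$ that loses $z$ hexagons. We find a colouring of $H$ with at most $z/w$ monochromatic edges. If $z\ge wm$, any colouring will do. Otherwise $z<L-1$, so there is a height $y^*\in\{1,\dots,L-1\}$ at which no brick $Q(x,y^*)$ is lost in any torus. For each $v$, all the vertices $(x,y^*)_v$ then have the same sign, and we use this as the colour of $v$.

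Suppose that $e_j=uv$ is monochromatic, and fix $x\in\{x_j,x_j+2,\dots,x_j+2w-2\}$. Consider the following hexagons:
\begin{itemize}
\item the cross hexagon through $(x+1,1)_u$ and $(x+1,1)_v$;
\item in both $T_u$ and $T_v$, and for $1\le y<y^*$, the brick $Q(x,y)$ if $y$ is even and the brick $Q(x+1,y)$ if $y$ is odd.
\end{itemize}
The brick at height $y$ contains $(x+1,y)$ and $(x+1,y+1)$. If none of these bricks is lost, then $(x+1,1)_u$ and $(x+1,1)_v$ have equal signs, and so the cross hexagon is lost. Thus the list contains a lost hexagon. Different pairs $(j,x)$ give disjoint lists, so each monochromatic edge accounts for $w$ lost hexagons.

By Lemma~\ref{count}, our colouring has at most $14\gamma/w$ monochromatic edges. If $\gamma\le\alpha\,g(G)$, then this is at most $28\alpha\uc(H)$ by~\eqref{upper}. The same inequalities apply to algorithms that only estimate the optimal value.
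\end{proof}

\section{One-sided cycles: proof of Theorem~\ref{structure}}\label{structsec}

We first show that orienting a given surface is an instance of Min UnCut, whose optimum is comparable to $\tau(\Pi)$ up to an error linear in the Euler genus. We then prove the rigidity lemma, and deduce that no orientable embedding can do much better.

\begin{Definition}
Let $\Pi$ be a cellular embedding of a connected graph, and choose an orientation for each quadrangle. An edge of the radial graph is \emph{violated} if the orientations on its two sides disagree. Let $\nu(\Pi)$ be the least possible number of violated edges.
\end{Definition}

If $\Pi$ has Euler genus $k$, then the boundaries of the quadrangles span a subspace of codimension $k$ in the binary cycle space of the radial graph. A set of violated edges has even degree at every node. Reversing one quadrangle adds its boundary to this set. The possible sets of violated edges therefore form one coset of this subspace.

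\begin{Lemma}\label{orient}
Let $\Pi$ be a cellular embedding of a connected graph $G$ with Euler genus $k$.
\begin{itemize}
\item[(i)] From a choice of orientations with $z$ violated edges, one can construct in polynomial time an orientable embedding of $G$ of genus at most $k/2+z$.
\item[(ii)] Let $N$ be a set of nodes, and suppose that every one-sided cycle has a vertex at radial distance at most $1$ from $N$. Then
\[
\tau(\Pi)\le\nu(\Pi)\le5(|N|+k).
\]
\end{itemize}
\end{Lemma}
\begin{proof}
(i) Cut the surface along the violated edges. The result is orientable, and has Euler genus at most $k$ by Lemma~\ref{surf}(i). A vertex of $G$ on $j\ge1$ violated edges is split into $j$ copies, and no edge of $G$ is cut. Cap the boundary circles and reunite the copies using at most $z$ tubes.

(ii) A cycle of $G$ that avoids the ends of the violated edges has an oriented neighbourhood. Each violated edge has only one end in $V(G)$, so $\tau(\Pi)\le\nu(\Pi)$.

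Let $X$ be the set of vertices at radial distance at most $1$ from $N$. Since $G-X$ has no one-sided cycle, its vertices have local orientations that agree along its edges. Use these to orient the quadrangles of all edges with an end outside $X$, and orient the other quadrangles arbitrarily. Let $Z$ be the set of violated edges. Each of them has an end in $X$, so both its ends lie within distance $2$ of $N$.

Let $F$ be a breadth-first forest with roots $N$, spanning the nodes within distance $2$ of $N$. Extend it to a maximal forest of $F\cup Z$ by adding at most $|N|$ edges. Now $Z$ is a sum of fundamental cycles of this larger forest. As the quotient space has dimension $k$, the coset of $Z$ contains a sum $Z'$ of at most $k$ fundamental cycles.

The set $Z'$ has at most $|N|+k$ edges outside $F$. Each edge of $Z'\cap F$ lies on the path in $F$ from an end of one of these edges to its root. Indeed, otherwise it would be the only edge of $Z'$ leaving the subtree below it, although $Z'$ has even degrees. Hence $\nu(\Pi)\le|Z'|\le5(|N|+k)$.
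\end{proof}

We shall need the rigidity lemma again in Section~\ref{algsec}, so we state it in a local form.

\begin{Definition}
Let $\Pi$ be a cellular embedding of a connected graph $P$. A set $A\subseteq V(P)$ is \emph{polyhedral} if its vertices have degree at least $3$, the faces incident with $A$ are bounded by cycles, and any two of these cycles are disjoint or meet in one vertex or in one edge. We write $P_A$ for the union of these cycles. It contains every edge incident with $A$.

Another embedding of $P_A$ \emph{agrees with $\Pi$ on} $U\subseteq A$ if, for suitable local orientations, the two embeddings have the same rotation at each vertex of $U$ and the same signature on each edge with both ends in $U$.
\end{Definition}

\begin{Lemma}\label{rigid}
There is an absolute constant $C_1$ with the following property. Let $A$ be polyhedral in an embedding $\Pi$ of Euler genus $k$, and let $\Pi^*$ be an embedding of $P_A$ in a compact surface of Euler genus $k^*$. Then one can find, in polynomial time, a set $N$ of at most $C_1(k+k^*)$ nodes of $\Pi$ such that $\Pi^*$ agrees with $\Pi$ on
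\[
U=\{v\in A: v\text{ has radial distance at least $2$ from }N\}.
\]
\end{Lemma}
\begin{proof}
In this proof, a face means a face of $\Pi$ incident with $A$, identified with its boundary cycle. Two distinct faces $F,F'$ \emph{cross} if their intersection number in $\Pi^*$ is odd. The \emph{support} of such a pair is $\{F,F'\}\cup V(F\cap F')$, a set of at most four nodes. Greedily choose a maximal family $(F_i,F_i')$, $i\le q$, of crossing pairs with disjoint supports, and let $N$ be the union of their supports.

We first check agreement. By maximality, no crossing pair has $V(F\cap F')\subseteq U$. Let $v\in U$ have edges $e_1,\dots,e_d$, in the cyclic order of $\Pi$. Two corners at $v$ with no common edge belong to faces that meet only in $v$. These faces do not cross, so the two pairs of edges do not alternate around $v$ in $\Pi^*$. It follows that $e_{i+2},\dots,e_{i-1}$ all lie on one side of the pair $e_i,e_{i+1}$. Thus $e_i$ and $e_{i+1}$ are consecutive in $\Pi^*$ for every $i$, and we may choose the local orientation so that the rotations coincide. If an edge with both ends in $U$ now had different signatures, then the two faces containing it would swap sides along it in $\Pi^*$. They meet nowhere else, so they would cross, which is impossible.

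It remains to bound $q$, and we may assume $q\ge k$. Call a vertex \emph{shared} if it lies on at least two of the $2q$ chosen faces. We count incidences between shared vertices and chosen faces. Vertices on three or more chosen faces contribute at most $6(2q+k)$, by Theorem~\ref{euler}(ii). Vertices on exactly two determine at most $3(2q+k)$ pairs of faces, by Theorem~\ref{euler}(i), and each pair contributes at most four incidences. The total is at most $18(2q+k)\le54q$.

Hence at least $q/2$ indices $i$ have at most $108$ shared vertices on $F_i\cup F_i'$. Among these, draw an arc from $j$ to $i\ne j$ if $F_j\cup F_j'$ meets $F_i\cap F_i'$. The supports are disjoint, so all out-degrees are at most $108$. There is therefore an independent set $I$ of at least $q/434$ indices.

Colour the vertices red or blue independently and uniformly at random. Keep $i\in I$ if all shared vertices in $V(F_i)\setminus V(F_i')$ are red and all those in $V(F_i')\setminus V(F_i)$ are blue. Some colouring keeps at least $2^{-108}|I|$ indices. Let $i\neq j$ be kept. A common vertex of $F_i$ and $F_j'$ would lie on neither $F_i'$ nor $F_j$, since $I$ is independent, and so would be both red and blue. Thus $F_i$ and $F_j'$ are disjoint.

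On the kept indices, the intersection numbers $F_i\cdot F_j'$ in $\Pi^*$ therefore form an identity matrix modulo $2$. Lemma~\ref{surf}(i) gives $2^{-108}q/434\le k^*$, and $|N|\le 4q$.
\end{proof}

We now reduce Theorem~\ref{structure} to the polyhedral case.

\begin{proof}[Proof of Theorem~\ref{structure}]
Apply Lemma~\ref{orient} with $N$ a smallest set of vertices meeting all one-sided cycles. This gives
\begin{equation}\label{nubound}
\nu(\Pi)\le 5(\tau(\Pi)+k)\qquad\text{and}\qquad g(G)\le k/2+\nu(\Pi),
\end{equation}
and the first inequality follows.

The second is trivial for $k=0$. For $k\ge1$ we prove, by induction on $|G|$ and with $C\ge4$ large, that
\begin{equation}\label{ind}
\tau(\Pi)\le C(g(G)+k)-2 .
\end{equation}

Let $S$ be a set of at most two vertices. The components $G_i$ of $G-S$ inherit cellular embeddings $\Pi_i$, obtained by capping their regular neighbourhoods. Their Euler genera $k_i$ satisfy $\sum k_i\le k$. Moreover,
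\[
\sum_i g(G_i)\le g(G)\qquad\text{and}\qquad \tau(\Pi)\le2+\sum_{i:\,k_i\ge1}\tau(\Pi_i).
\]
If $\sum k_i<k$, or if at least two of the $k_i$ are positive, then~\eqref{ind} follows by induction. We may therefore assume that, for every such $S$, some component $G_S$ of $G-S$ has $k_i=k$.

By Lemma~\ref{surf}(iii), all faces of $G_S$ in the original surface are discs. A closed curve meeting $G$ at most twice can be moved so that it meets $G$ only in some such set $S$. It then lies in a face of $G_S$, and so is contractible.

Suppose that some $G-S$ has a second component $K$. Let $K^+$ be the subgraph induced by $K$ and its neighbours. This is connected and disjoint from $G_S$, so it lies in a disc and has no one-sided cycle. Form $G'$ by deleting $K$; if $K$ has two non-adjacent neighbours $x,y$, also add an edge $xy$, drawn along a path through $K$. Then $G'$ is a connected minor of $G$ containing $G_S$, and so is cellularly embedded in the same surface.

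A one-sided cycle of $G$ that visits $K$ must leave $K^+$. Replacing its passage through $K$ by the edge between the two neighbours of $K$ gives a one-sided cycle of $G'$ on a subset of its vertices. So $\tau$ has not decreased, and~\eqref{ind} again follows by induction.

We are left with the case where $G$ is $3$-connected. By Lemma~\ref{surf}(iv), the set $V(G)$ is polyhedral. Apply Lemma~\ref{rigid} with $\Pi^*$ an orientable embedding of genus $g(G)$. A cycle within $U$ is two-sided in $\Pi^*$, and hence in $\Pi$. Lemma~\ref{orient}(ii) now gives
\[
\tau(\Pi)\le5\bigl(C_1(k+2g(G))+k\bigr),
\]
which implies~\eqref{ind} for large $C$. The last assertion of the theorem follows from $\eg(G)\le2g(G)$.
\end{proof}

\section{The algorithm: proof of Theorem~\ref{alg}}\label{algsec}

To use Theorem~\ref{structure}, we need an embedding to start from. Most of this section is devoted to finding one:

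\begin{Proposition}\label{start}
Given a connected graph $G$, one can find in polynomial time a cellular embedding of $G$, not necessarily orientable, of Euler genus $O(g(G))$.
\end{Proposition}

We shall delete edges that can later be restored at no cost (Lemma~\ref{irrelevant}), and then use local search to break what remains into few planar pieces. We begin by counting pieces.

\begin{Definition}
Let $B\subseteq V(G)$. A \emph{$B$-piece} consists of a component of $G-B$, called its \emph{interior}, together with the edges from this component to $B$ and their ends in $B$, called its \emph{attachments}. A piece is \emph{flat} if it has at most two attachments and is planar after these are made adjacent.

A \emph{patch} is a planar subgraph $P$ with a set $T\subseteq V(P)$ of \emph{terminals}, such that $P$ contains every edge of $G$ incident with $V(P)\setminus T$.
\end{Definition}

Thus a planar piece is a patch whose terminals are its attachments.

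\begin{Lemma}\label{pieces}
Let $\eg(G)\le k$ and $B\subseteq V(G)$.
\begin{itemize}
\item[(i)] There are at most $6(|B|+k)$ non-flat $B$-pieces, and their numbers of attachments sum to at most $14(|B|+k)$.
\item[(ii)] For each $r\ge1$ there is a constant $c_r$ such that at most $c_rk$ non-planar $B$-pieces have $r$ or fewer attachments.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) Contract each interior to a vertex. By Theorem~\ref{euler}, the pieces with three or more attachments have at most $6(|B|+k)$ attachments in total, and the pieces with exactly two determine at most $3(|B|+k)$ pairs of vertices. Returning to $G$, contract one piece for each such pair into an edge. Every other non-flat piece with at most two attachments, taken with this edge if it has two, is a non-planar graph meeting the rest in an edge, a vertex or nothing. By Theorem~\ref{additive}, there are at most $k$ of these. Adding up gives both bounds.

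(ii) Suppose there are $q$ such pieces. Let the \emph{load} of a vertex of $B$ be the number of them attached to it, and put $M=24r^2$. For some $j\in\{0,\dots,2r-1\}$, at least $q/2$ of the pieces have no attachment with load in $(M^j,M^{j+1}]$. Let $B'$ be the set of vertices with load above $M^{j+1}$, so that $|B'|\le rq/M^{j+1}$.

From these $q/2$ pieces we can greedily choose at least $q/(2rM^j)$ that pairwise meet only in $B'$. In the graph formed by them and $B'$, they are non-flat $B'$-pieces. By~(i),
\[
\frac{q}{2rM^j}\le 6\Bigl(\frac{rq}{M^{j+1}}+k\Bigr)=\frac{q}{4rM^j}+6k ,
\]
and so $q\le24rM^{2r}k$.
\end{proof}

The next lemma is our second application of rigidity. It is also the step at which orientability may be lost.

\begin{Lemma}\label{irrelevant}
There is an absolute constant $C_2$ such that the following holds for each fixed $b\ge1$. Let $G$ be connected with no flat piece, and let $P$ be a patch with at most $b$ terminals and treewidth greater than $C_2b^{2/3}$. Then one can find in polynomial time an edge $e$, lying on a cycle, such that any embedding of $G-e$ can be turned in polynomial time into an embedding of $G$ of no larger Euler genus.
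\end{Lemma}
\begin{proof}
Passing to a component, we may assume that $P$ is connected. Embed it in the sphere. Let $\ell=O(\log(b+1))$ be the least integer with
\begin{equation}\label{ell}
\Bigl(1+\frac1{28C_1}\Bigr)^{\ell-1}\ge2b .
\end{equation}
Since $\ell\sqrt{b+1}=O(b^{2/3})$, Theorem~\ref{wall}(i) provides, for large $C_2$, a wall containing $b+1$ disjoint subwalls of height $100\ell$. Their perimeters bound disjoint closed discs, and one of these discs, say $D$, contains no terminal.

Let $o$ be a central vertex of the corresponding subwall, and let $e$ be an edge of the wall at $o$. Define the \emph{level} of a node of $P$ to be its radial distance from $o$; vertices have even levels. The concentric cycles of the subwall ensure that all nodes of level at most $10\ell+5$ lie in the interior of $D$.

\smallskip
\emph{Step 1: polyhedral layers.}
A simple closed curve in $D$ that meets $P$ only in one or two vertices encloses no vertex, since $G$ has no flat piece. Hence each face in $D$ is bounded by a cycle, and any two vertices common to two faces in $D$ are joined by an edge lying on both faces. Two faces in $D$ cannot be bounded by the same triangle, so they meet in at most a vertex or an edge. Also, $G$ has minimum degree at least $3$.

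For $1\le i\le\ell$, the set $A_i$ of vertices with level $10i-2$, $10i$ or $10i+2$ is therefore polyhedral. The vertices of $P_{A_i}$ have levels in $[10i-4,10i+4]$, so these subgraphs are disjoint and avoid $e$.

Let $\Pi'$ be a cellular embedding of $G-e$ in a surface $\Sigma'$ of Euler genus $k'$. Let $\gamma_i$ be the Euler genus of a regular neighbourhood of $P_{A_i}$ in $\Sigma'$, and put $s_i=\gamma_1+\dots+\gamma_i$, with $s_0=0$. Lemma~\ref{rigid} gives sets $N_i$ of at most $C_1\gamma_i$ nodes such that $\Pi'$ agrees with the embedding of $P$ on the vertices of $A_i$ at distance at least $2$ from $N_i$.

\smallskip
\emph{Step 2: a curve around $o$.}
Fix $i$, and take the sum modulo $2$ of the boundaries of all quadrangles that have a node of level less than $10i$. This sum uses only nodes of levels $10i$ and $10i+1$, and it winds an odd number of times around $o$ in $D$. So it contains a radial cycle $\Gamma_0$ enclosing $o$.

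Call a vertex \emph{clean} if it lies on $\Gamma_0$ and has distance at least $4$ from $N_i$. A face of $P$ at a clean vertex has all its vertices in $A_i$ and at distance at least $2$ from $N_i$. It is therefore also a face of $\Pi'$.

Walk around $\Gamma_0$. At each vertex that is not clean, make a detour of length at most $3$ to a node of $N_i$ and back, and mark the visit to that node. If some node has two marked visits, split the closed walk at these visits, and keep the part that winds an odd number of times around $o$, with the junction marked. Repeat this for as long as possible.

Throughout, every visit to a vertex that is not clean lies within three steps of a marked visit. At the end there are at most $|N_i|$ marked visits. The final walk thus contains a radial cycle $\Gamma$ enclosing $o$ on which the number $a$ of vertices that are not clean satisfies
\[
a\le7|N_i|\le7C_1\gamma_i .
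\]
All levels on $\Gamma$ are at least $10i-3$. Hence the disc $D_\Gamma\subseteq D$ bounded by $\Gamma$ contains $e$ and all $P_{A_j}$ with $j<i$ in its interior.

\smallskip
\emph{Step 3: replacing the inside of the curve.}
Let $\Lambda$ be the union of the edges of $\Gamma$ incident with clean vertices. If $a=0$ then $\Lambda=\Gamma$, and otherwise $\Lambda$ consists of at most $a$ disjoint arcs. It passes only through clean vertices and through faces common to both embeddings. So it has a copy in $\Sigma'$, along which the edges from inside $D_\Gamma$ arrive on one side and all other edges arrive on the other.

Delete from $G-e$ the vertices and edges in the interior of $D_\Gamma$. Take a thin compact subsurface of $\Sigma'$ that contains the remaining graph and has the copy of $\Lambda$ on its boundary. It is disjoint from $P_{A_j}$ for $j<i$, so its Euler genus is at most $k'-s_{i-1}$ by Lemma~\ref{surf}(i).

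Glue $D_\Gamma$, with everything drawn in it including $e$, to this subsurface along $\Lambda$. If $a=0$, this caps a boundary circle, and in any case it raises the Euler genus by at most $2a$. We now have an embedding of $G$, except that $a$ vertices appear twice. Identifying their copies gives an embedding of $G$ with Euler genus at most
\[
k'-s_{i-1}+4a\le k'-s_{i-1}+28C_1\gamma_i .
\]

\smallskip
\emph{Step 4: conclusion.}
We are done if $28C_1\gamma_i\le s_{i-1}$ for some $i$. Otherwise $s_1\ge1$ and $s_i\ge(1+\frac1{28C_1})s_{i-1}$ for all $i$, so that $s_\ell\ge2b$ by~\eqref{ell}. In this case, delete the edges and non-terminal vertices of $P$. What remains has a neighbourhood of Euler genus at most $k'-2b$. Draw $P$ on a separate sphere and identify the two copies of each terminal, at a total cost of at most $2b$.

All of these steps can be carried out in polynomial time.
\end{proof}

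Call $G$ \emph{$r$-reduced} if it has no flat piece and, for $1\le b\le r$, every patch with $b$ terminals has treewidth at most $C_2b^{2/3}$. In such a graph, patches can be subdivided cheaply:

\begin{Lemma}\label{split}
There is an absolute constant $t\ge2$, independent of $r$, with the following property. Let $G$ be $r$-reduced, and let $P$ be a patch with terminal set $T$, where $|T|=b\le r$. Then there is a set $X$ of at most $b$ non-terminal vertices of $P$ such that every $(T\cup X)$-piece of $P$ has at most $t$ attachments.
\end{Lemma}
\begin{proof}
We show by induction on $b$ that $b-b^{3/4}$ vertices suffice. If $b\le t$, take $X=\emptyset$. Otherwise, let $P_1,P_2$ and $S$ be as in Theorem~\ref{wall}(ii). If $t$ is large, then $|S|\le C_2b^{2/3}+1\le b^{3/4}/50$.

Each $P_i$ is a patch with terminal set $(T\cap V(P_i))\cup S$, of size $b_i\le3b/4$, and $b\le b_1+b_2\le b+2|S|$. Hence
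\[
b_1^{3/4}+b_2^{3/4}\ge b\,(3b/4)^{-1/4}\ge1.07\,b^{3/4}.
\]
Let $X$ consist of $S\setminus T$ and the sets given by induction for $P_1$ and $P_2$. Then
\[
|X|\le b+3|S|-1.07\,b^{3/4}\le b-b^{3/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{start}]
We may assume that $G$ is not planar. Write $g=g(G)$, and let $r=st$, where $s$ is a large absolute constant chosen below.

We first simplify the graph. If there is a flat piece, we delete its interior and, if it has two attachments, make them adjacent. Any embedding of the new graph extends to the old one, by drawing the piece in a small disc beside that edge or at its single attachment.

If there is no flat piece, we look for a patch with $b\le r$ terminals and treewidth greater than $C_2b^{2/3}$, and delete the edge given by Lemma~\ref{irrelevant}. This search takes polynomial time. Indeed, by Lemma~\ref{pieces}(i) applied to the patch itself, a patch with terminal set $T$ consists of $T$, some edges within $T$, and at most $6|T|$ of the $T$-pieces; and a fixed bound on treewidth can be tested in polynomial time.

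Repeating these operations gives a connected $r$-reduced minor of the input. Its genus is at most $g$, and its embeddings can be converted back without increasing the Euler genus. From now on, $G$ denotes this minor.

Call $B\subseteq V(G)$ \emph{valid} if every $B$-piece is planar and has at most $t$ attachments. Start with the valid set $V(G)$. As long as some valid set can be obtained by exchanging at most $r$ vertices of the current set for fewer vertices, make such an exchange. This takes polynomial time. We claim that the final set $B$ satisfies
\begin{equation}\label{small}
|B|=O(g).
\end{equation}

We may assume that $|B|\ge g$. Form a bipartite graph $J$ by contracting the interior of each $B$-piece to a vertex and subdividing each edge within $B$. Then $J$ has genus at most $g$, and its vertices outside $B$ have degree at most $t$. By Lemma~\ref{pieces}(i) and Theorem~\ref{euler}(i), we have $|J|=O(|B|)$.

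Apply Theorem~\ref{sep} to $J$, and replace each deleted vertex outside $B$ by its neighbours. We obtain $B'\subseteq B$ such that every component of $J-B'$ has at most $s$ vertices, and
\[
|B'|\le C_3t\bigl(\sqrt{g|B|}+|B|/\sqrt s\bigr)
\]
for an absolute constant $C_3$. Every $B'$-piece of $G$ then has at most $s$ vertices of $B$ in its interior, and at most $st=r$ attachments.

Consider a planar $B'$-piece with $b$ attachments. Exchanging the vertices of $B$ in its interior for the set from Lemma~\ref{split} gives a valid set. Since the search has stopped, this interior contains at most $b$ vertices of $B$. By Lemma~\ref{pieces}(ii), there are at most $2c_rg$ non-planar $B'$-pieces. Summing over all pieces with Lemma~\ref{pieces}(i), we find
\[
|B|\le|B'|+14(|B'|+2g)+2sc_rg .
\]
Choose $s\ge(30C_3t)^2$. Then $|B|/2\le O(\sqrt{g|B|})+O(g)$, which proves~\eqref{small}.

Finally, draw each $B$-piece and each edge within $B$ on its own sphere. By Lemma~\ref{pieces}(i) and Theorem~\ref{euler}(i), this uses $O(|B|+g)=O(g)$ copies of vertices of $B$. Identifying copies of the same vertex embeds $G$ with Euler genus $O(g)$. We then undo the simplifications.
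\end{proof}

We can now complete the algorithm.

\begin{proof}[Proof of Theorem~\ref{alg}]
Since the genus is additive over components, we may assume that $G$ is connected. Let $\Pi$ be the embedding from Proposition~\ref{start}, with Euler genus $k=O(g(G))$.

Fix a reference orientation for each quadrangle. We build a graph $H$ with one vertex for each quadrangle, and one path for each of the $2m$ radial edges. The path joins the quadrangles on the two sides of the radial edge (so it is closed if they coincide) and has new internal vertices. Its length is $3$ if the reference orientations violate this radial edge, and $4$ otherwise. Thus $H$ is a simple graph with at most $8m$ edges.

A $2$-colouring of the quadrangles specifies which reference orientations to reverse. It extends properly along a path exactly when the corresponding radial edge is then not violated, and otherwise it extends with one monochromatic edge. Hence $\uc(H)=\nu(\Pi)$, and any colouring of $H$ gives orientations with at most as many violated edges as it has monochromatic edges.

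By~\eqref{nubound} and Theorem~\ref{structure}, we have $\nu(\Pi)=O(g(G))$. Running the algorithm for Min UnCut on $H$ and applying Lemma~\ref{orient}(i), we obtain an orientable embedding of genus at most
\[
k/2+\alpha(8m)\,\nu(\Pi)=O(\alpha(8m))\,g(G).
\]
The last assertion follows from Theorem~\ref{uncut}(i).
\end{proof}

\section{Discussion}\label{discussion}

Our results explain why Euler's formula stops giving good approximations for sparse graphs. For the random graphs of~\cite{dkk}, short cycles are so rare that the choice of embedding hardly matters. For the graphs of Section~\ref{hardsec}, the short cycles are plentiful and easy to list, but it is hard to decide which of them an orientable surface must give up. Theorems~\ref{structure} and~\ref{alg} show that, up to a constant factor, this is the only difficulty in any graph.

The best possible ratio lies between a superconstant function and $O(\sqrt{\log n})$, and we have not determined it. By Theorems~\ref{hard} and~\ref{alg}, progress at either end is equivalent to the same progress for Min UnCut.

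The constants in Sections~\ref{structsec} and~\ref{algsec} are very large, and so is the exponent in the running time. It would be useful to have a practical version of the algorithm, and to know the best constants in Theorem~\ref{structure}. In particular, the formula for the projective plane~\cite{fhrr} suggests asking whether $g(G)=\tau(\Pi)/2+O(k)$ holds for every embedding of Euler genus $k$.

\end{document}
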